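\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nz}{Nz}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\Mul}{Mul}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ann}{Ann}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{Hilbert's tenth problem for Noetherian rings\\ of dimension at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

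\begin{document}
\maketitle

\begin{abstract}
We prove that every Noetherian ring of Krull dimension at least $2$ has an undecidable existential theory, with at most three constants. Nothing is assumed about the characteristic, the residue fields or excellence. Together with a theorem of Moret-Bailly, this gives a negative answer to Hilbert's tenth problem over every Noetherian domain of dimension at least $2$ which is not local Henselian. This last restriction cannot be dropped.

It also follows that a Noetherian ring whose first-order theory is decidable, in the pure language of rings, has dimension at most $1$.
\end{abstract}

\noindent\textsl{AMS classification:} 11U05, 03B25, 13E05, 13J15, 13L05.

\section{Introduction}

\subsection{Existential theories.}
Rings are commutative with unit. Fix a ring $A$ and finitely many elements of $A$, called \emph{constants}, and consider polynomials with coefficients in the subring they generate. To decide the \emph{existential theory} of $A$ with these constants is to decide which systems
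$$F_1=\dots=F_r=0,\qquad G_1\neq0,\ \dots,\ G_s\neq0$$
have a solution in $A$. If inequations are forbidden, we get the \emph{positive existential theory}, whose decision problem is \emph{Hilbert's tenth problem} over $A$. For $A=\ZZ$ it is undecidable, by Davis, Putnam, Robinson and Matiyasevich \cite{Mat}. All our undecidability statements are proved by a computable reduction from this case.

\subsection{The condition (C), and earlier work.}\label{Earlier}
After adding finitely many constants, the two problems become equivalent as soon as $A$ satisfies the condition studied in \cite{MB07}:
\begin{center}
(C)\qquad $A\setminus\{0\}$ has a positive existential definition with constants in $A$.
\end{center}
Moret-Bailly proves there that \emph{a Noetherian domain which is not local Henselian satisfies} (C) \cite[\S3]{MB07}, and that (C) fails for excellent Henselian local rings of positive dimension \cite[\S4]{MB07}. This compares the two problems for nearly all Noetherian domains, but does not tell whether they are decidable.

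Undecidability has been established for particular families of rings. Among them are polynomial rings \cite{Den78,Den79}, function fields of complex varieties of dimension $\geq2$ \cite{KR,Eis}, semilocal and holomorphy rings of function fields of characteristic $0$ \cite{MB05,MBS}, and most function fields over large fields \cite{Daans}. Infinite finitely generated rings were settled in \cite{KP,ABHS}, and the case of $\QQ$ is the subject of the recent preprint \cite{OAI}. These results use finite generation, of the ring or of its fraction field, over some base.

For power series rings in several variables, Delon \cite{Delon} proved that the full first-order theory is undecidable. In the other direction, Artin approximation makes Hilbert's tenth problem \emph{decidable} over rings such as $\CC[[x,y]]$, with constants $x,y$; see \cite{BDLD}.

\subsection{Results.}
We show that dimension alone is enough.

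\subsubsection{Existential theories.}
Let $A$ be a Noetherian ring of dimension $\geq2$. Then:
\begin{itemize}
\item the existential theory of $A$, with three suitable constants, is undecidable (\ref{ThExist});
\item if $A$ is a domain, one can take as constants \emph{any} two elements $x,y$ such that the ideal $(x,y)$ has a minimal prime of height $2$ (\ref{ThExist});
\item the $\forall\exists$-theory of $A$, without constants, is undecidable (\ref{ThPure}).
\end{itemize}
The bound on the dimension is sharp, since $\ZZ_p$ and $\CC[[t]]$ have decidable theories \cite{AK}.

\subsubsection{Hilbert's tenth problem.}
If $A$ is a Noetherian domain of dimension $\geq 2$ which is not local Henselian, then Hilbert's tenth problem over $A$, with finitely many constants, is undecidable (\ref{ThH10}).

Apart from rings coming from algebraic varieties, this covers affinoid domains of dimension $\geq2$, rings such as $\ZZ_p[[x,y]][1/p]$ and $\CC[[x,y,z]]_{(x,y)}$, and non-excellent rings. Henselian local rings must be excluded (\ref{Hens}). We make no claim about fraction fields.

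\subsection{Remarks on the methods.}
Almost nothing is known about which equations can be solved in an arbitrary ring $A$. So we attach to each Diophantine equation $F=0$ a system with two properties. If $F$ has an integer zero, the system has a solution in a localization of $\ZZ[x,y]$. If the system has a solution in a certain regular local ring $R\supset A$, then $F$ has an integer zero. Any ring lying between the two is then undecidable.

The solutions are truncated theta series of the Tate curve (see \cite[VII]{DR}). We weaken the classical quadratic theta relations to ideal memberships, which survive truncation. These relations are used twice. In Section \ref{SecNz} they turn an inequation in $A$ into an inequation along a curve of $\Spec R$. In Section \ref{SecPow} they express that two elements are congruent to powers of two others, with the same exponent. This second step rests on a first-order form of Tate's uniformization, which we prove directly (\ref{Rigid}).

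Several ideas are borrowed. Testing integrality through the non-divisibility of a valuation goes back to J.~Robinson. An auxiliary polynomial which acquires a root by Hensel's lemma in the case to be excluded is used, with central simple algebras, in \cite{Daans}. Reading an integer as the derivative of a power map is Denef's idea \cite{Den78}. Recovering multiplication from multiplication by powers of $p$ is due to Denef \cite{Den79} and Pheidas \cite{Ph87}; Lemma \ref{Arith} is a variant.

\section{Generalities and reminders}

\subsection{Surfaces.}\label{Surf}
We use two standard facts; see \cite{Lip} and \cite[Resolution of Surfaces]{Stacks}.
\begin{enumerate}
\item Let $C$ be a complete Noetherian local domain of dimension $2$, and $t\in C\setminus\{0\}$. There is a proper birational morphism $S\to\Spec C$, with $S$ integral and regular of dimension $2$, such that the zero set of $t$ on $S$ is a strict normal crossings divisor.
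\item Let $R$ be a regular local ring of dimension $2$, and $I$ a nonzero ideal. There is a finite composite $S\to\Spec R$ of blow-ups at closed points such that $I\cO_S$ is invertible. For such an $S$ we have $H^i(S,\cO_S)=0$ for all $i>0$.
\end{enumerate}
The \emph{radical} of a ring always means its Jacobson radical.

\subsection{Charts.}\label{Chart}
Let $A$ be a domain and $x,y\in A$. A \emph{chart} for $(A,x,y)$ is a regular local ring $R\supset A$ of dimension $2$, with regular parameters $\xi,\eta$ and residue characteristic $p\geq0$, such that
$$x\in\xi^aR^\times,\qquad y\in\xi^b\eta^cR^\times,\qquad p\in yA$$
for some integers $a\geq1$, $b\geq0$, $c\geq1$. Its \emph{type} is $(a,b,c,p)$. We write $\nu$ for the valuation of the discrete valuation ring $R/(\eta)$, and also for its composite with $R\to R/(\eta)$. Thus $\nu(x)=a$.

\begin{lem}\label{ChartEx}
Let $A$ be a Noetherian domain, and $\fq$ a prime of height $2$ which is minimal over an ideal $(x_1,x_2)$. Then there are $x,y\in\{x_1,x_2\}\cup\ZZ\cdot1$ such that $(A,x,y)$ has a chart dominating $A_\fq$.
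\end{lem}

\begin{proof}
Let $C$ be a quotient of dimension $2$ of the completion of $A_\fq$ by a minimal prime. By flatness, $A\to C$ is injective. The elements $x_1,x_2$ form a system of parameters of $C$, so no prime of height $1$ contains both.

If $C$ has mixed characteristic $(0,p)$, put $y=p$. Otherwise put $y=x_2$. In both cases the residue characteristic belongs to $yA$. Choose a prime $\fp$ of $C$ of height $1$ containing $y$, and then $x\in\{x_1,x_2\}$ outside $\fp$.

Apply \ref{Surf}(i) to $t=xy$. A point of $S$ above $\fp$ is neither generic nor closed. Let $z$ be a closed point in its closure, and $R=\cO_{S,z}$. Then $R$ dominates $C$ and has dimension $2$, and the chosen point is defined by a prime element $\eta$ of $R$ which divides $y$ but not $x$. As $x$ is not a unit, it has a prime factor $\xi$. By the normal crossings condition, $\xi,\eta$ are regular parameters and are the only prime factors of $xy$.
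\end{proof}

Sections \ref{SecTheta} to \ref{SecArith} are devoted to the following statement, which has no Noetherian hypothesis.

\begin{thm}\label{Main}
Fix a type $(a,b,c,p)$. To each $F\in\ZZ[T_1,\dots,T_m]$ one can effectively attach an existential formula $\Phi_F(x,y)$ of the language of rings such that, for every domain $A$ and all $x,y\in A$:
\begin{enumerate}
\item if $F$ has a zero in $\ZZ^m$, and if $xy\neq0$, $x\notin A^\times$ and $p\in yA$, then $\Phi_F(x,y)$ holds in $A$;
\item if $\Phi_F(x,y)$ holds in $A$, and if $(A,x,y)$ has a chart of type $(a,b,c,p)$, then $F$ has a zero in $\ZZ^m$.
\end{enumerate}
\end{thm}

\subsection{A reduction, and standing assumptions.}\label{Stand}
In both parts of \ref{Main}, $x$ is not a unit, so $A_1=(1+xA)^{-1}A$ is a domain containing $A$. Its radical contains $x$, and a chart for $A$ is a chart for $A_1$. An existential formula over $A_1$ is translated into one over $A$ by writing each quantified variable as $t/(1+xt')$ and clearing denominators.

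We may therefore assume, until the end of Section \ref{SecArith}, that
\begin{center}
\emph{$A$ is a domain, $xy\neq0$, $p\in yA$, and $x$ lies in the radical of $A$.}
\end{center}
Then every finite subset of $A$ lies in a Noetherian subring $A_0$ whose radical contains $x$: take a finitely generated subring $A_{00}\ni x$ and invert $1+xA_{00}$.

We fix a prime number $\ell\geq5$ with $\ell>c$, and put $k=b+2c+1$. Our formulas will have $x$ and $y$ as unwritten free variables.

\section{Theta polygons}\label{SecTheta}

\subsection{Definition.}
Let $B$ be a ring, $\pi\in B$ and $n\geq5$. A \emph{$\pi$-polygon} of length $n$ in $B$ is a family $(f_j)_{j\in\ZZ/n\ZZ}$ of elements of $B$ such that, with $I$ the ideal they generate,
\begin{align}
f_{j-1}f_{j+1}-\pi f_j^2&\in\pi^2I^2&&\text{for all }j,\tag{P1}\\
f_if_j&\in\pi I^2&&\text{if }i-j\notin\{0,1,-1\}.\tag{P2}
\end{align}
For fixed $n$ these conditions are positive existential, so they are preserved by ring homomorphisms. We first build polygons from units of $B[1/\pi]$, and then recover a unit from a polygon.

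\begin{lem}\label{Theta}
Let $B$ be a Noetherian ring, $\pi$ a non-zero-divisor in its radical, and $w\in B[1/\pi]^\times$. For every large enough integer $s$, all the elements
$$M_m=\pi^{\,s+m(m-1)/2}\,w^m\qquad(m\in\ZZ)$$
belong to $B$. Fix such an $s$, and $n\geq5$. Then for $T$ large enough the sums
$$f_j=\sum_{|m|\leq T,\ m\equiv j\bmod n}M_m$$
form a $\pi$-polygon, whose ideal contains $\pi^{2s}$.
\end{lem}

\begin{proof}
If $\pi^tw$ and $\pi^tw^{-1}$ lie in $B$, so does $\pi^{t|m|}w^m$. This gives the first assertion, and shows that $M_m\to0$ $\pi$-adically as $|m|\to\infty$. We work in the $\pi$-adic completion $\widehat B$. It is Noetherian and faithfully flat over $B$, and its ideals are closed.

Put $L_{2m}=M_m^2$ and $L_{2m+1}=M_mM_{m+1}$. Comparing exponents gives
\begin{equation}\label{Prod}
M_mM_{m+e}=\pi^{\lfloor e^2/4\rfloor}L_{2m+e}\qquad(m,e\in\ZZ).
\end{equation}
Consider the convergent series
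$$\theta_j=\sum_{m\equiv j\bmod n}M_m,\qquad \Theta_j=\sum_{m\equiv j\bmod 2n}L_m,$$
and the ideals $J=(\theta_j)_j$, $J'=(\Theta_j)_j$ and $H=(M_m)_m$ of $\widehat B$. Summing \eqref{Prod} we get
$$\theta_i\theta_j=\sum_{e\equiv i-j\bmod n}\pi^{\lfloor e^2/4\rfloor}\,\Theta_{2j+e}.$$
Hence $J^2\subset J'$, and $\theta_i\theta_j\in\pi J'$ if $i-j\notin\{0,\pm1\}$. Since $n\geq5$, we also have
$$\theta_j^2\equiv\Theta_{2j},\qquad\theta_j\theta_{j+1}\equiv\Theta_{2j+1},\qquad\theta_{j-1}\theta_{j+1}\equiv\pi\Theta_{2j}\pmod{\pi^2J'}.$$
By Nakayama's lemma $J'=J^2$, so $(\theta_j)$ is a $\pi$-polygon.

By \eqref{Prod} again, the $L_m$ generate $H^2$, and we have $M_m\theta_m\equiv L_{2m}$ and $M_m\theta_{m+1}\equiv L_{2m+1}$ modulo $\pi H^2$. Nakayama's lemma gives $H^2=HJ$. In particular $\pi^{2s}=M_0^2\in J$.

For $T$ large we have $f_j-\theta_j\in\pi^{2s+2}\widehat B\subset\pi^2J$. Then the $f_j$ generate $J$, and $f_if_j\equiv\theta_i\theta_j$ modulo $\pi^2J^2$. All the required memberships thus hold in $\widehat B$, hence in $B$ by faithful flatness.
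\end{proof}

\begin{prop}\label{Rigid}
Let $R$ be a regular local ring of dimension $2$ with regular parameters $\xi,\eta$. Let $\pi\in R$ be a nonzero element whose prime factors are exactly $\xi$ and $\eta$. Let $(f_j)$ be a $\pi$-polygon in $R$, with ideal $I\neq0$.

Then there is $u\in R[1/\pi]^\times$ with the following property. If $\rho:R\to V$ is a local homomorphism to a discrete valuation ring such that $\rho(\pi f_0)\neq0$ and $\rho(I)V=\rho(f_0)V$, then
$$\rho(f_1)/\rho(f_0)\in\rho(u\pi^m)\,\bigl(1+\rho(\pi)V\bigr)\quad\text{for some }m\in\ZZ.$$
\end{prop}

\begin{proof}
Take $S\to\Spec R$ as in \ref{Surf}(ii), and let $Z\subset S$ be the subscheme $\pi=0$. It contains all closed points of $S$, and its complement is $\Spec R[1/\pi]$.

The support of $Z$ is a strict normal crossings divisor whose dual graph is a tree. Indeed this holds on $\Spec R$, and each blow-up either subdivides an edge or attaches a leaf. Constant sheaves on irreducible spaces are flasque, so the Zariski cohomology group $H^1(Z,\ZZ)$ is that of the graph, and vanishes.

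Let $U_j$ be the open set where $f_j$ generates $I\cO_S$; these sets cover $S$. On $U_j$ we have the regular function $s_j=f_{j+1}/f_j$. For $z\in Z\cap U_j$, condition (P1) reads
\begin{equation}\label{Local}
f_{j-1}f_{j+1}\in\pi f_j^2\,(1+\pi\cO_{S,z}).
\end{equation}
So $s_j$ divides $\pi$ in $\cO_{S,z}$. If $z$ also lies in $U_{j-1}$, then \eqref{Local} gives $s_j\in\pi s_{j-1}(1+\pi\cO_{S,z})$.

By (P2), $Z\cap U_i\cap U_j$ is empty unless $i-j\in\{0,\pm1\}$. In particular no point of $Z$ lies in three of the $U_j$. Assigning the value $1$ to each ordered pair $(j-1,j)$ therefore defines a \v{C}ech cocycle on $Z$. As $H^1(Z,\ZZ)=0$, there are locally constant functions $m_j:Z\cap U_j\to\ZZ$ with $m_j=m_{j-1}+1$ on the overlaps. Consequently, for $z\in Z\cap U_j$, the rational function
$$u_z=\pi^{-m_j(z)}s_j$$
is independent of $j$ up to a factor in $1+\pi\cO_{S,z}$.

Choose an open neighbourhood $\Omega\subset U_j$ of $z$ such that $m_j$ is constant on $\Omega\cap Z$ and $s_j$ is invertible on $\Omega\setminus Z$. The fractional ideals $u_z\cO_\Omega$ glue to an invertible fractional ideal $\cL$ on $S$, equal to $\cO_S$ outside $Z$. The classes of the $u_z$ glue to a generator of $\cL/\pi\cL$, so $\cL/\pi\cL\cong\cO_Z$.

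Since $H^1(S,\cO_S)=H^2(S,\cO_S)=0$, we have $H^1(Z,\cO_Z)=0$. Multiplication by $\pi$ is thus surjective on the finite $R$-module $H^1(S,\cL)$, which must be zero. Hence our generator lifts to some $u\in H^0(S,\cL)$, and
$$u\in u_z(1+\pi\cO_{S,z})\qquad\text{for all }z\in Z.$$
This $u$ generates $\cL$ at all closed points, hence everywhere. So $u\in R[1/\pi]^\times$.

Now let $\rho$ be as in the statement. Since $\rho(\pi)\neq0$ and $S$ is proper over $R$, it extends to a local homomorphism $\cO_{S,z}\to V$ for some $z\in Z$. If $z\in U_j$, then $\rho(f_j)V=\rho(I)V=\rho(f_0)V\neq0$, so $f_0/f_j$ is a unit at $z$. Thus $z\in U_0$, and $f_1/f_0\in u\pi^{m_0(z)}(1+\pi\cO_{S,z})$. Applying $\rho$ ends the proof.
\end{proof}

\section{Non-vanishing along a curve}\label{SecNz}

\subsection{The formula Nz.}
For $g,h\in A$, let $\Nz(g,h)$ be the following condition:
\begin{quote}
there are $r\in(g,h)$ and an $x$-polygon $(f_0,\dots,f_{\ell-1})$ in the ring
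$$A'=A[W]/(W^{2\ell}-hW^\ell+r^{2\ell})$$
such that $f_j\in AW^j+AW^{j+\ell}$ for each $j$, and such that the ideal $(f_0,\dots,f_{\ell-1})$ of $A'$ contains a nonzero element of $A$.
\end{quote}
The algebra $A'$ is free of rank $2\ell$ over $A$, and its structure constants are polynomials in $h,r$. So $\Nz$ is an existential formula. It is our only source of inequations.

\begin{prop}\label{PropNz}
Let $g,h\in A$.
\begin{enumerate}
\item If the ideal $(g,h)$ contains a power of $x$, then $\Nz(g,h)$ holds.
\item Let $V\supset A$ be a discrete valuation ring, with normalized valuation $v$, such that $v(x)=0$ and $0<v(h)<\ell$. If $\Nz(g,h)$ holds, then $v(g)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $r\in(g,h)$ be a power of $x$. Choose $A_0\ni h$ as in \ref{Stand}, and put
$$B=A_0[W]/(W^{2\ell}-hW^\ell+r^{2\ell}),\qquad B_0=A_0+A_0W^\ell,$$
so that $B=\bigoplus_{0\leq j<\ell}W^jB_0$. Since $B$ is finite free over $A_0$, the element $x$ is a non-zero-divisor in its radical. The relation $W^\ell(h-W^\ell)=r^{2\ell}$ shows that $W^\ell$ is a unit of $B_0[1/x]$. Apply \ref{Theta} with $\pi=x$, $w=W$ and $n=\ell$. We get a polygon with $f_j\in B\cap W^jB_0[1/x]=W^jB_0$, whose ideal contains a power of $x$. Its image in $A'$ is as required.

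(ii) Suppose $v(g)>0$. Then $v(r)>0$, so $v(r^{2\ell}/h^2)>0$. By Hensel's lemma, $U^2-U+r^{2\ell}/h^2$ has a root which is a unit of the completion $\widehat V$. Multiplying by $h$, we get a root of $U^2-hU+r^{2\ell}$ in $\widehat V$ with valuation $v(h)$. Let $\omega$ be an $\ell$-th root of it in a finite extension, to which we extend $v$. Then $v(\omega)=v(h)/\ell>0$.

Map $A'$ to this extension by $W\mapsto\omega$, and keep the notation $f_j$ for the images. They are not all zero, because their ideal contains a nonzero element of $A$. If $f_j\neq0$, then $v(f_j)\in jv(h)/\ell+\ZZ$. These classes are distinct, since the prime $\ell$ does not divide $v(h)$. So the minimum of the $v(f_j)$ is attained at exactly one index $j$.

Divide (P1), for this index, by $f_j^2$. All the ratios $f_i/f_j$ with $i\neq j$ have positive valuation, and so does $\omega$. We obtain $v(x+x^2\beta)>0$ for some $\beta\in A$. This is absurd, as $v(x)=0$ and $1+x\beta\in A^\times$.
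\end{proof}

\subsubsection{Remark.}
If $A$ is a regular local ring with regular parameters $x,y$, then $\Nz(g,y)$ holds exactly when $g\notin yA$. Thus, in $\CC[[x,y]]$, non-vanishing modulo $y$ is existential, although the quotient $\CC[[x]]$ does not satisfy (C).

\section{Simultaneous powers}\label{SecPow}

\subsection{The formula Pow.}
Given $d,\lambda_1,\lambda_2,\mu_1,\mu_2\in A$, put
$$\pi=xy,\qquad\lambda_0=\mu_0=1,\qquad h_i=y-\lambda_id^k\quad(i=0,1,2).$$
Let $\Pow(d;\lambda_1,\lambda_2;\mu_1,\mu_2)$ be the conjunction of the following existential conditions:
\begin{itemize}
\item[(a)] $d\in xA$, the $\lambda_i$ and $\mu_i$ lie in $1+xA$, and $\Nz(d,y)$ holds;
\item[(b)] there is a $\pi$-polygon $(f_j)$ of length $5$ in $A$, with ideal $I$, such that for $i=0,1,2$,
$$\Nz(f_0,h_i),\qquad I\subset(f_0,h_i),\qquad f_1-\mu_if_0\in(df_0,h_i).$$
\end{itemize}
Informally, (b) says that $f_1/f_0$ is congruent to $\mu_i$ modulo $d$ on the curve $h_i=0$.

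\begin{prop}\label{PropPow}
Let $d\in xA$ and $\lambda_1,\lambda_2,\mu_1,\mu_2\in1+xA$.
\begin{enumerate}
\item Suppose that $d$ is a power of $x$, and that for some $N\in\ZZ$ we have $\mu_i\equiv\lambda_i^N$ modulo $(y,d)$ for $i=1,2$. Then $\Pow(d;\lambda_1,\lambda_2;\mu_1,\mu_2)$ holds.
\item Suppose that $\Pow(d;\lambda_1,\lambda_2;\mu_1,\mu_2)$ holds, and let $R$ be a chart of type $(a,b,c,p)$. Then $d\notin\eta R$, and there is $N\in\ZZ$ such that
$$\mu_i^c\equiv\lambda_i^N\pmod{(\eta,d)R}\qquad(i=1,2).$$
\end{enumerate}
\end{prop}

\begin{proof}
(i) Condition (a) follows from \ref{PropNz}(i). For (b), apply \ref{Theta} to a subring $A_0\ni y$ as in \ref{Stand}, with $n=5$, $w=(y/d^k)^N$ and $T\geq1$. Take $s$ so large that every $M_m$ is a monomial in $x,y$ with nonnegative exponents.

In $A/(h_i)$ we have $y=\lambda_id^k$, with $\lambda_i$ a unit. Substituting in these monomials gives $M_m=\pi^{s+m(m-1)/2}\lambda_i^{Nm}$. The integer $m(m-1)/2$ is zero for $m=0,1$ and positive otherwise. Hence, modulo $(\pi^{s+1},h_i)$,
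$$f_0\equiv\pi^s,\qquad f_1\equiv\lambda_i^N\pi^s,\qquad f_2\equiv f_3\equiv f_4\equiv0.$$
So $(f_0,h_i)=(\pi^s,h_i)$. This ideal contains $I$. It also contains $(xd^k)^s$, which gives $\Nz(f_0,h_i)$. Finally $y$ and $\pi$ belong to $(d,h_i)$, so $f_1-\mu_if_0\in(df_0,h_i)$.

\smallskip
(ii) We first find one branch of each curve $h_i=0$, and then compare the values on these branches of the unit given by \ref{Rigid}.

By \ref{PropNz}(ii) applied to $R_{(\eta)}$, in which $y$ has valuation $c<\ell$, we have $d\notin\eta R$. Put $\delta=\nu(d)\geq1$, and write $d\equiv\varepsilon\xi^\delta$ modulo $\eta$, with $\varepsilon\in R^\times$. Put
$$\eta'=\eta/\xi^{2\delta},\qquad R'=R[\eta']_{(\xi,\eta')}.$$
This is a regular local ring dominating $R$, with regular parameters $\xi,\eta'$. In it, $d/\xi^\delta$ is a unit congruent to $\varepsilon$ modulo $\xi^\delta$. Therefore
$$h_i=\xi^{b+2c\delta}\,h_i',\qquad h'_i=\varepsilon_i'\,\eta'^{\,c}-\varepsilon''_i\,\xi^{(b+1)\delta-b},$$
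where $\varepsilon_i',\varepsilon_i''$ are units of $R'$, and the last exponent is positive.

Let $\varpi_i$ be a prime factor of $h'_i$ in $R'$. It divides neither $\xi$ nor $\eta'$, and reduction modulo $\xi$ shows that its multiplicity is at most $c$. So \ref{PropNz}(ii) applies to $R'_{(\varpi_i)}$ and shows that $\varpi_i$ does not divide $f_0$. In particular $I\neq0$.

Choose a discrete valuation ring $V_i$ dominating the one-dimensional local domain $R'/(\varpi_i)$, and let $\rho_i:R'\to V_i$ be the resulting map. It kills $h_i$, but not $\pi f_0$. Scale the valuation $v_i$ of $V_i$ so that $v_i(\rho_i(\xi))=1$. From $\rho_i(h_i)=0$ we get
\begin{equation}\label{Slope}
v_i(\rho_i(\eta))=(k\delta-b)/c>2\delta.
\end{equation}
The kernel of $R\to V_i/\rho_i(\xi)^\delta V_i$ thus contains $\eta$ and $\xi^\delta$, but not $\xi^{\delta-1}$. Hence it is $(\eta,\xi^\delta)=(\eta,d)R$.

By (b), we have $\rho_i(I)V_i=\rho_i(f_0)V_i$, and $\rho_i(f_1)/\rho_i(f_0)$ is a unit congruent to $\rho_i(\mu_i)$ modulo $\rho_i(\xi)^\delta$. Let $u\in R[1/\pi]^\times$ be given by \ref{Rigid}. Since $\pi\in\eta R$, there are integers $m_i$ such that $\rho_i(u\pi^{m_i})$ is a unit, and
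\begin{equation}\label{Value}
\rho_i(u\pi^{m_i})\equiv\rho_i(\mu_i)\pmod{\rho_i(\xi)^\delta}.
\end{equation}
Up to units of $R$, both $u$ and $\pi$ are Laurent monomials in $\xi,\eta$. By \eqref{Slope}, their valuations do not depend on $i$, so neither does $m_i$. Changing $u$, we may assume $m_i=0$.

Let $N$ be the exponent of $\eta$ in $u$. Then $u^c=\varepsilon_0\,\xi^ty^N$ with $\varepsilon_0\in R^\times$ and $t\in\ZZ$, and so
$$\rho_i(u^c)=\rho_i\bigl(\varepsilon_0\,\xi^{t+k\delta N}(d/\xi^\delta)^{kN}\lambda_i^N\bigr).$$
As this is a unit, $t+k\delta N=0$. Put $\gamma=\varepsilon_0\varepsilon^{kN}\in R^\times$. By \eqref{Value} and our computation of the kernel,
$$\mu_i^c\equiv\gamma\lambda_i^N\pmod{(\eta,d)R}\qquad(i=0,1,2).$$
The case $i=0$ gives $\gamma\equiv1$, and the other two cases give the result.
\end{proof}

\section{Coding Diophantine equations}\label{SecArith}

We now prove Theorem \ref{Main}. Bounded denominators will be removed by the following observation.
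\begin{equation}\label{Denom}
\text{If $t\in\QQ$ and $e\,t^e\in\ZZ$ for some integer $e\geq1$, then $t\in\ZZ$.}
\end{equation}
Indeed, the $e$-th power of the denominator of $t$ divides $e$, and $e<2^e$.

\subsection{Proof of Theorem \ref{Main} for $p=0$.}
Let $\Int(t)$ be the formula $\Pow(x^2;1+x,1;1+tx,1)$. By \ref{PropPow}(i), it holds for all $t\in\ZZ$.

Conversely, suppose that $\Int(t)$ holds and that $R$ is a chart of the given type. By \ref{PropPow}(ii), there is $N\in\ZZ$ with $1+ctx\equiv1+Nx$ modulo $x^2$ in $R/(\eta)$. In this domain $x$ is neither zero nor a unit. So the image of $t$ in the residue field of $R$, which has characteristic $0$, is $N/c$.

In view of \eqref{Denom}, we can take for $\Phi_F$ the formula
$$\exists t_1,\dots,t_m\quad F(t_1,\dots,t_m)=0\ \wedge\ \bigwedge_i\bigl(\Int(t_i)\wedge\Int(t_i^c)\bigr).\eqno{\square}$$

\subsection{Elementary systems.}
From now on $p$ is a prime. An \emph{elementary system} is a finite set of equations of the forms $t=1$, $t+t'=t''$ and $t\cdot t'=t''$, where $t,t',t''$ are unknowns. A \emph{$p$-solution} is a solution in $\NN$ in which the first factor of every product is a power of $p$ (possibly $1$).

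\begin{lem}\label{Arith}
From $F$ one can compute an elementary system $\Sigma_F$ such that:
\begin{enumerate}
\item if $F$ has a zero in $\ZZ^m$, then $\Sigma_F$ has a $p$-solution;
\item if $\Sigma_F$ has a solution in $a^{-1}\NN$, then $F$ has a zero in $\ZZ^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Write each variable of $F$ as a difference of two unknowns, and move the negative terms of the equation to the other side. Introduce unknowns for all intermediate results in the computation of both sides, and in the computation of the $a$-th powers of the first $2m$ unknowns. We get an elementary system which is solvable in $\NN$ if $F$ has an integer zero, and which satisfies (ii) by \eqref{Denom}.

Now replace each equation $\alpha\cdot\beta=\gamma$ by the following conditions, with new unknowns $q_0,q_1,q_2,z,z',e,e'$:
\begin{gather*}
\alpha\leq q_0,\qquad\beta\leq q_0,\qquad a^2(q_0^2+\gamma)+2\leq q_1,\\
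q_2-1=(q_1-1)z,\qquad(q_2-1)\alpha=(q_1-1)z',\\
z=\beta+(q_1-1)e,\qquad z'=\gamma+(q_1-1)e'.
\end{gather*}
Expand, move negative terms, and add unknowns for the inequalities and the intermediate results. The conditions become an elementary system in which the first factor of each product is one of the $q_i$.

If $\alpha\beta=\gamma$ in $\NN$, choose for $q_0$, and then for $q_1$, large powers of $p$. Put $q_2=q_1^\beta$ and $z=\sum_{0\leq i<\beta}q_1^i$. Then $e=(z-\beta)/(q_1-1)$ lies in $\NN$, and we take $z'=\alpha z$ and $e'=\alpha e$. This proves (i).

Conversely, suppose the conditions hold in $a^{-1}\NN$. Since $q_1>1$, we have $z'=\alpha z$. Hence $\gamma-\alpha\beta=(q_1-1)(\alpha e-e')$ is an integer multiple of $(q_1-1)/a^2$. Its absolute value is at most $q_0^2+\gamma<(q_1-1)/a^2$, so $\gamma=\alpha\beta$. Thus (ii) is preserved.
\end{proof}

\subsection{Proof of Theorem \ref{Main} for $p>0$.}
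Let $\Mul(q,g,g')$ be the formula
$$\Pow\bigl(x(qg')^c;\ 1+x,\ 1+xg;\ 1+q,\ 1+qg'\bigr).$$
The formula $\Phi_F$ asserts that there are elements $g_t\in A$, one for each unknown $t$ of $\Sigma_F$, satisfying $\Nz(g_t,y)$ and
\begin{align*}
&g_t=x&&\text{for each equation }t=1,\\
&g_tg_{t'}=g_{t''}&&\text{for each equation }t+t'=t'',\\
&\Mul(g_t,g_{t'},g_{t''})&&\text{for each equation }t\cdot t'=t''.
\end{align*}

If $P$ is a power of $p$ and $n\in\NN$, then $\Mul(x^P,x^n,x^{Pn})$ holds. This is \ref{PropPow}(i) with $N=P$, because $p\in yA$. So a $p$-solution of $\Sigma_F$ provides witnesses $g_t=x^t$ for $\Phi_F$. With \ref{Arith}(i), this proves \ref{Main}(i).

Conversely, let $R$ be a chart of the given type, and let $(g_t)$ be witnesses for $\Phi_F$. By \ref{PropNz}(ii) applied to $R_{(\eta)}$, each $\nu(g_t)$ is finite. We claim that the numbers $\nu(g_t)/a$ solve $\Sigma_F$. By \ref{Arith}(ii), this will finish the proof.

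Only the products need checking. Suppose that $\Mul(q,g,g')$ holds, with $\nu(q)$, $\nu(g)$ and $\nu(g')$ finite. For a nonzero integer $e$, let $e_p$ be the largest power of $p$ dividing $e$. The ring $R/(\eta)$ has characteristic $p$, so
$$\nu\bigl((1+z)^e-1\bigr)=e_p\,\nu(z)\qquad\text{whenever }\nu(z)>0.$$
In particular, $(1+q)^c-1$ and $(1+qg')^c-1$ both have valuation less than that of $d=x(qg')^c$. The integer $N$ given by \ref{PropPow}(ii) is therefore nonzero, and satisfies
$$N_p\,a=c_p\,\nu(q),\qquad N_p\,\bigl(a+\nu(g)\bigr)=c_p\,\bigl(\nu(q)+\nu(g')\bigr).$$
Subtracting, we get $\nu(g')=(N_p/c_p)\,\nu(g)=\nu(q)\nu(g)/a$, which is the claim.\qed

\section{Noetherian rings}

\subsection{Notation.}\label{Alpha}
For a formula $\Phi$ and a new variable $\alpha$, let $\Phi^\alpha$ be obtained by replacing each atomic formula $G=0$ by $\alpha G=0$. Then $\Phi^\alpha$ holds in a ring $A$ if and only if $\Phi$ holds in $A/\Ann(\alpha)$. If $\Phi$ is existential, so is $\Phi^\alpha$.

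\begin{thm}\label{ThExist}
Let $A$ be a Noetherian ring.
\begin{enumerate}
\item If $A$ is a domain, and $(x_1,x_2)$ is an ideal with a minimal prime of height $2$, then the existential theory of $A$ with constants $x_1,x_2$ is undecidable.
\item If $\dim A\geq2$, there are three constants with which the existential theory of $A$ is undecidable.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Choose $x$, $y$ and a chart by \ref{ChartEx}, and apply \ref{Main} to the type of this chart. Then $\Phi_F(x,y)$ holds in $A$ if and only if $F$ has an integer zero.

(ii) There is a minimal prime $\fp$ with $\dim A/\fp\geq2$. It is an associated prime, so $\fp=\Ann(\alpha)$ for some $\alpha\in A$. Any prime of height $2$ of $A/\fp$ is minimal over an ideal with two generators; lift them to $x_1,x_2\in A$. By (i) and \ref{Alpha}, the constants $\alpha,x_1,x_2$ have the required property.
\end{proof}

\begin{thm}\label{ThH10}
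Let $A$ be a Noetherian domain of dimension $\geq2$ which is not local Henselian. Then Hilbert's tenth problem over $A$, with finitely many suitable constants, is undecidable. The same holds for every Noetherian ring having such a domain as a quotient.
\end{thm}

\begin{proof}
By Moret-Bailly's theorem recalled in \ref{Earlier}, $A\setminus\{0\}$ is defined by a positive existential formula. Take the constants of any such formula, together with any $x_1,x_2$ as in \ref{ThExist}(i). Inequations can then be eliminated effectively, and \ref{ThExist}(i) gives the first assertion. The second follows, since membership in a finitely generated ideal is positive existential.
\end{proof}

\begin{thm}\label{ThPure}
The $\forall\exists$-theory of a Noetherian ring $A$ of dimension $\geq2$, in the language of rings without further constants, is undecidable. In particular, a Noetherian ring with decidable first-order theory has dimension at most $1$.
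\end{thm}

\begin{proof}
As in the proof of \ref{ThExist}, there are $\alpha_0,x_0,y_0\in A$ such that $A/\Ann(\alpha_0)$ is a domain and $(A/\Ann(\alpha_0),x_0,y_0)$ has a chart, say of type $(a,b,c,p)$. Let $\Psi(x,y)$ say that the ring is a domain, that $xy\neq0$, that $x$ is not a unit, and that $y$ divides $p$. It is a conjunction of universal and existential formulas. Hence
$$\forall\alpha\,\forall x\,\forall y\ \bigl(\Psi^\alpha(x,y)\Rightarrow\Phi_F^\alpha(x,y)\bigr)$$
can be written as a $\forall\exists$-sentence. If $F$ has an integer zero, this sentence holds in $A$ by \ref{Main}(i). If it holds in $A$, we evaluate it at $(\alpha_0,x_0,y_0)$ and obtain an integer zero of $F$ by \ref{Main}(ii).
\end{proof}

\subsection{The Henselian case.}\label{Hens}
We recall why the restriction in \ref{ThH10} is needed; the argument is well known (compare \cite{BDLD}). Let $B$ be a finitely generated ring, $\fm$ a maximal ideal, and $B^h$ the henselization of $B_\fm$, which is excellent. By the approximation theorem in the form stated in \cite[\S2]{MB07}, a system of equations over $B$ is solvable in $B^h$ if and only if it is solvable in all the finite rings $B/\fm^n$. So the unsolvable systems can be enumerated. The solvable ones can be enumerated too, by searching through the \'etale neighbourhoods of $\fm$.

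Hilbert's tenth problem with coefficients in $B$ is therefore decidable over $B^h$, and over its completion, where the same systems are solvable. For instance, over $\ZZ_p[[x]]$ with the constant $x$, systems of equations are decidable. By \ref{ThExist}, systems of equations and inequations are not.

\subsection{Other rings.}
Theorem \ref{Main} applies to every domain having a chart. So if $R$ is a regular local ring containing a field, with regular parameters $x_1,\dots,x_n$ and $n\geq2$, then \emph{every} subring of $R$ containing $x_1$ and $x_2$ has an undecidable existential theory with these two constants. Indeed, $R_{(x_1,x_2)}$ is a chart. If the subring satisfies (C), Hilbert's tenth problem over it is undecidable as well. By \cite[\S6]{MB07}, this is the case for the ring of holomorphic functions on a reduced irreducible Stein space of dimension $\geq2$, viewed inside the local ring at a smooth point.

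\end{document}
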